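# Measure equivalence of surface group extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to measure equivalence the surface bundles over surfaces and over graphs whose monodromy is not injective and contains a pseudo-Anosov class. The commensurability class of the monodromy group is a complete invariant. We also prove that an extension of a product of two surface groups is superrigid for measure equivalence when its monodromy on each factor is injective and contains a pseudo-Anosov class. Both results come from a rigidity theorem for couplings of surface groups with a pseudo-Anosov symmetry, which needs no integrability hypothesis. The proofs use bounded cohomology, geodesic laminations and singular flat geometry.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus at least $2$, and let $N=\pi_1(\Sigma)$. A *surface group extension* is a countable group $\Gamma$ with an exact sequence
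$$1\to N\to\Gamma\to Q\to 1 .$$
Its *monodromy* is the associated map $Q\to \mathrm{Out}(N)$. We always assume that the image lies in the orientation preserving mapping class group $\mathrm{Mod}(\Sigma)$; this costs at most a subgroup of index two. We call $\Gamma$ *irreducible* if the image contains a pseudo-Anosov class. We call $\Gamma$ a *bundle group* if $Q$ is a finitely generated nonabelian free group, or the fundamental group of a closed oriented surface of genus at least $2$.

The coarse geometry of $\Gamma$ often determines its monodromy. Farb and Mosher [FM] classified the word hyperbolic surface-by-free groups up to quasi-isometry. Mosher [Mos] determined the fiber respecting quasi-isometries of irreducible extensions, and Margolis [Ma] proved quasi-isometric rigidity for many extensions in which $Q$ has infinitely many ends.

We study the corresponding classification problem for measure equivalence. Two countable groups are *measure equivalent* if they admit a *coupling*: a standard measure space with commuting measure preserving actions of the two groups, each having a fundamental domain of finite measure. Superrigidity is known for mapping class groups [Ki1], and for Torelli groups and surface braid groups [CK]. Those proofs use the many Dehn twists in the group. They do not apply, for example, to a bundle whose monodromy group is generated by one pseudo-Anosov class.

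The difficulty is that $N$ is measure equivalent to a free group, so a coupling need not respect the circle at infinity of $N$. Bader, Furman and Sauer [BFS] proved that *integrable* couplings of surface groups do respect it, and observed that integrability cannot be dropped. We show that a single pseudo-Anosov symmetry can replace integrability, and that it gives a stronger conclusion.

### Statement of results

Let $K$ be the centralizer of $N$ in $\Gamma$. It is isomorphic to the kernel of the monodromy. Put $\bar\Gamma=\Gamma/K$, so that
$$N<\bar\Gamma<\mathrm{Aut}(N)<\mathrm{Homeo}(\partial N).$$
We use primes for a second extension. A *commensuration* is a homeomorphism $\phi\colon\partial N\to\partial N'$ such that $\phi N\phi^{-1}$ and $N'$ are commensurable, meaning that their intersection has finite index in both. Commensurations form a countable set $\mathcal C(N,N')$.

We say that $\Gamma,\Gamma'$ have *commensurable monodromy* if some commensuration makes $\phi\bar\Gamma\phi^{-1}$ commensurable with $\bar\Gamma'$. In other words, finite index subgroups of the two monodromy groups lift to the same group on a common finite cover. For cyclic monodromy this is the fibered commensurability of [CSW].

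**Theorem 1.1 (Classification).** *Let $\Gamma$ be an irreducible bundle group with non-injective monodromy, and let $\Gamma'$ be any bundle group. The following are equivalent:*

1. *$\Gamma$ and $\Gamma'$ are measure equivalent.*
2. *The monodromy of $\Gamma'$ is not injective, and $\Gamma,\Gamma'$ have commensurable monodromy.*

*If $Q$ and $Q'$ are both free, these hold if and only if $\Gamma$ and $\Gamma'$ have isomorphic finite index subgroups. Moreover, every countable group measure equivalent to $\Gamma$ has a finite index subgroup which maps onto a finite index subgroup of $\bar\Gamma$.*

Suppose for instance that the two monodromy groups are generated by pseudo-Anosov classes with stretch factors $\lambda,\lambda'$. Measure equivalence then forces $\log\lambda/\log\lambda'\in\mathbf Q$. So the surface bundles with any fixed fiber and base of genus at least $2$ fall into infinitely many measure equivalence classes.

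With two fibers we obtain the strongest form of rigidity. Call two groups *virtually isomorphic* if they become isomorphic after passing to finite index subgroups and dividing by finite normal subgroups.

**Theorem 1.2 (Superrigidity).** *Let $\Gamma$ be a countable group with normal subgroups $N_i=\pi_1(\Sigma_i)$, $i=1,2$, such that $N_1\cap N_2=1$. Suppose that each monodromy $\Gamma/N_1N_2\to\mathrm{Out}(N_i)$ is injective and has a pseudo-Anosov class in its image. Then every countable group measure equivalent to $\Gamma$ is virtually isomorphic to $\Gamma$.*

One example is the fundamental group of the mapping torus of $h_1\times h_2$ on $\Sigma_1\times\Sigma_2$, for any pseudo-Anosov maps $h_1,h_2$. By contrast, the group of the mapping torus of $h_1$ alone is measure equivalent to every closed hyperbolic $3$-manifold group. Another example is the fiber square $\Gamma_H\times_H\Gamma_H$, where $H<\mathrm{Mod}(\Sigma)$ is any subgroup containing a pseudo-Anosov class and $\Gamma_H$ is its preimage in $\mathrm{Aut}(N)$.

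Both theorems rest on a measurable counterpart of Mosher's theorem. A coupling $\Omega$ of $\Gamma$ and $\Gamma'$ *preserves fibers* if there are an $N$-invariant, $\Gamma'$-equivariant map $\Omega\to\Gamma'/N'$ and an $N'$-invariant, $\Gamma$-equivariant map $\Omega\to\Gamma/N$. Equivalently, its two cocycles can be chosen to send $N$ into $N'$ and $N'$ into $N$. We let $\Gamma\times\Gamma'$ act on homeomorphisms $\partial N\to\partial N'$ by $(\gamma,\gamma')\phi=\gamma'\phi\gamma^{-1}$.

**Theorem 1.3 (Fiber preserving couplings).** *Let $\Gamma,\Gamma'$ be surface group extensions, with $\Gamma$ irreducible. Every fiber preserving coupling $\Omega$ admits a unique equivariant map $\Omega\to\mathcal C(N,N')$. In particular, if such a coupling exists then $\Gamma$ and $\Gamma'$ have commensurable monodromy.*

Nothing is assumed about $Q$, $Q'$ or the monodromy of $\Gamma'$. The proof reduces to a statement about the surface groups alone. Let $\Omega$ be a coupling of $N$ and $N'$, and let $h\in\mathrm{Aut}^+(N)$. An *$h$-symmetry* of $\Omega$ is a measure preserving automorphism $T$, together with an $N\times N'$-invariant map $\theta\colon\Omega\to\mathrm{Aut}^+(N')$, such that
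$$T\big((n,n')\omega\big)=\big(h(n),\theta_\omega(n')\big)\,T\omega .$$

**Theorem 1.4 (Pseudo-Anosov symmetries).** *If a coupling $\Omega$ of $N$ and $N'$ has an $h$-symmetry with $h$ pseudo-Anosov, then there is an equivariant map $\Omega\to\mathcal C(N,N')$.*

### Outline of the proof of Theorem 1.4

A coupling lets us evaluate bounded cocycles of $N$ on the fundamental class of $\Sigma'$. Without integrability, the result may be nonzero on the coboundary of an unbounded cochain. In §3 we show that a pseudo-Anosov symmetry prevents this. We approximate such a cochain by the integral of a function on the unit tangent bundle. We split that function into two pieces, one vanishing near the attracting lamination and one near the repelling lamination. Forward iteration kills the first piece and backward iteration kills the second.

It follows that the coupling has maximal Euler number. In §4 we deduce, following [BFS] and [Io], that it gives an equivariant family of circle homeomorphisms.

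In §5 we use these homeomorphisms to conjugate $N'$ into the symmetry group of the pair of laminations. A step of this kind occurs for quasi-isometries in [FM, §6], where the symmetry group is controlled by Schwartz's pattern rigidity theorem. Our homeomorphisms have no known regularity, so we use the combinatorics of rectangles in a flat surface instead.

The remaining sections find the fibers in an arbitrary coupling (§6), construct the equivalences required by Theorem 1.1 (§7), and prove Theorems 1.1 and 1.2 (§8).

## 2. Preliminaries

All maps are measurable, and null sets are ignored. Fix hyperbolic structures on $\Sigma$ and $\Sigma'$, and identify $\partial N$ with $\partial\mathbf H^2$.

### 2.1. Couplings

For a coupling $(\Omega,m)$ of $\Gamma$ and $\Gamma'$, put $X=\Gamma'\backslash\Omega$ and $Y=\Gamma\backslash\Omega$. These carry finite measures, also written $m$, which are invariant under $\Gamma$ and $\Gamma'$ respectively. A fundamental domain for $\Gamma'$ is the same thing as a $\Gamma'$-equivariant map $\Omega\to\Gamma'$. An invariant subset of positive measure is again a coupling.

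**Lemma 2.1 (Atoms).** *Let $\Gamma,\Gamma'$ act on spaces $Z,Z'$, and let $\Phi$ be an equivariant map from $\Omega$ to a countable invariant set of bijections $Z\to Z'$. If $\Phi=\phi$ on a set of positive measure, then $\phi$ conjugates the image of $\Gamma$ to a group commensurable with the image of $\Gamma'$.*

*Proof.* The map $\Phi$ pushes the measure on $X$ to a finite $\Gamma$-invariant measure on the set of cosets $\Gamma'\psi$. The coset $\Gamma'\phi$ is an atom, so its $\Gamma$-orbit is finite. This gives one of the two finite index conditions, and the other is symmetric. ∎

A homeomorphism of $\partial N$ commuting with a finite index subgroup of $N$ fixes a dense set of attracting points, so it is the identity. Here is the measurable version of this fact; compare [BFS].

**Lemma 2.2 (Uniqueness).** *A coupling of $N$ and $N'$ has at most one equivariant map to $\mathrm{Homeo}(\partial N,\partial N')$.*

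*Proof.* Given two such maps $\phi,\tilde\phi$, the map $\psi=\phi^{-1}\tilde\phi$ is defined on $X$ and satisfies $\psi_{nx}=n\psi_xn^{-1}$. Let $n\ne1$ have attracting and repelling points $n^+,n^-$. By Poincaré recurrence, a subsequence of $n^{-k}\psi_xn^k$ converges to $\psi_x$ for almost every $x$. If $\psi_x(n^+)\ne n^+$, this sequence converges to the constant $n^-$ away from $n^-$, which is impossible. So $\psi_x$ fixes every attracting point. ∎

### 2.2. Laminations

We refer to [CB] for the following facts. A pseudo-Anosov $h\in\mathrm{Aut}^+(N)$ preserves two $N$-invariant geodesic laminations $\Lambda^\pm$ of $\mathbf H^2$. They have transverse measures $\mu^\pm$ of full support, with $h_*\mu^\pm=\lambda^{\pm1}\mu^\pm$ and $\lambda>1$.

* Every neighborhood of a leaf contains uncountably many leaves. The complementary regions are finite sided ideal polygons, and their sides are dense in $\Lambda^\pm$. A geodesic crossing no leaf of $\Lambda^\pm$ is a leaf or a diagonal of one of these polygons, and it crosses $\Lambda^\mp$.
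* Every closed geodesic crosses both laminations, and no leaf is asymptotic to a closed geodesic.
* After replacing $h$ by a power, each complementary polygon $P$ of $\Lambda^-$ has its vertices fixed by some $g\in Nh$. On each open arc between consecutive vertices, the iterates $g^k$ converge locally uniformly to a point of that arc.

Let $\hat\Lambda^\pm\subset T^1\Sigma$ be the set of vectors tangent to geodesics which cross no leaf of $\Lambda^\pm$. These two sets are compact and disjoint.

**Lemma 2.3 (Iterating a geodesic).** *Let $\gamma$ be a geodesic in $\mathbf H^2$ each of whose endpoints is fixed by a nontrivial element of $N$. Let $U$ be a neighborhood of $\hat\Lambda^+$. For all large $k$, every tangent vector of the geodesic $h^k\gamma$ projects into $U$.*

*Proof.* In $\Sigma$, the geodesic $\gamma$ is asymptotic to a closed geodesic at each end. Compactness gives two consequences. First, leaves of $\Lambda^\pm$ cross $\gamma$ at angles bounded away from zero, so leaves crossing it at distant points are disjoint. Second, every sufficiently long segment of $\gamma$ crosses $\mu^-$-mass at least some fixed $b>0$.

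If the lemma fails, then for infinitely many $k$ there is a segment $J_k\subset h^k\gamma$ of bounded length crossing $\mu^+$-mass at least some $\epsilon>0$. Apply $h^{-k}$ to the two outermost leaves of $\Lambda^+$ meeting $J_k$. We get two leaves crossing $\gamma$, with $\mu^+$-mass at least $\epsilon\lambda^k$ between them. Their distance along $\gamma$ therefore tends to infinity.

For large $k$ these two leaves are separated by a set of leaves of $\Lambda^-$ of mass at least $b$. The image of that set under $h^k$ has mass at least $b\lambda^k$, and all its leaves cross $J_k$. This is impossible for segments of bounded length. ∎

## 3. The fundamental class of a coupling

In §§3–5, $\Omega$ is a coupling of $N$ and $N'$ with an $h$-symmetry $T$, and $h$ is pseudo-Anosov. Note that $T^k$ is an $h^k$-symmetry for every $k\in\mathbf Z$.

### 3.1. Two ways to evaluate a cocycle

A *$j$-cochain* is an $N$-invariant function $c\colon X\times N^{j+1}\to\mathbf R$ which is bounded in $x$ for each fixed tuple. It is *bounded* if the bound is uniform. The coboundary $\delta$ is the usual alternating sum. We often regard $c$ as an $N'$-invariant function of $\omega\in\Omega$.

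We use repeatedly that two equivariant choices of vertices in a bounded cocycle give cocycles differing by the coboundary of a bounded cochain. This follows from the standard prism homotopy.

Fix a finite chain $z$ representing $[\Sigma]\in H_2(N;\mathbf R)$. For a $2$-cocycle $c$, let $e(c)$ be the conditional expectation of $c(\cdot\,;z)$ on the $N$-invariant subsets of $X$. It depends only on the class of $c$ in ordinary cohomology. Hence
$$|e(c)|\le\|\Sigma\|\,\|c\|_\infty, \tag{3.1}$$
where $\|\Sigma\|=2|\chi(\Sigma)|$ is the simplicial volume. Let $\mathrm{or}$ be the orientation cocycle of the circle, with values $0,\pm1$. Evaluated on an $N$-orbit in the circle, it has $e(\mathrm{or})=\|\Sigma\|$.

The second evaluation uses $\Sigma'$. Choose an $N$-equivariant map $f'\colon\Omega\to N$, and put $f'_\omega(n')=f'(n'^{-1}\omega)$. For a bounded $2$-cocycle $c$, the formula
$$(n_0',n_1',n_2')\mapsto\int_Y c\big(\omega;f'_\omega n_0',f'_\omega n_1',f'_\omega n_2'\big)\,dm(\omega)$$
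defines a bounded real cocycle of $N'$. Let $L(c)$ be its value on $[\Sigma']$. This does not depend on $f'$, and it has the following properties.

* **(L1)** $L$ vanishes on coboundaries of bounded cochains.
* **(L2)** $L$ is continuous under uniformly bounded pointwise convergence.
* **(L3)** $|L(c)|\le m(Y)\,\|\Sigma'\|\,\|c\|_\infty$.
* **(L4)** $L(T^*c)=L(c)$, where $T^*c(\omega;n_0,n_1,n_2)=c(T\omega;h(n_0),h(n_1),h(n_2))$.

Only (L4) needs comment. Define another $N$-equivariant map $f''$ by $f''(T\omega)=h(f'(\omega))$. Then $h\circ f'_\omega=f''_{T\omega}\circ\theta_\omega$. Split $\Omega$ into the countably many invariant sets on which $\theta$ is constant, and use that each value of $\theta$ fixes $[\Sigma']$.

**Proposition 3.1 (Fundamental class respected).** *There is an $N$-invariant function $w\in L^1(X)$ such that $L(c)=\int_X w\,e(c)\,dm$ for every bounded $2$-cocycle $c$.*

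The main point is to extend (L1) to unbounded cochains whose coboundary is bounded.

### 3.2. Cochains defined by integration

Let $\psi\colon X\times T^1\mathbf H^2\to\mathbf R$ be bounded, $N$-invariant, uniformly Lipschitz in the vector, and odd under $v\mapsto -v$. As in [BG], put
$$q_\psi(x;p,p')=\int_{[p,p']}\psi(x,\cdot),$$
the integral being over the unit tangent vectors of the geodesic segment.

Two sides of a hyperbolic triangle approach each other exponentially fast as they leave the inscribed circle. Hence $\delta q_\psi$ is bounded. For the same reason it extends, by taking limits, to a bounded alternating cocycle on triples in $\mathbf H^2\cup\partial\mathbf H^2$. We give it the value zero when two vertices coincide.

For a point $a$ of the closed disc put $c^a_\psi(x;n_0,n_1,n_2)=\delta q_\psi(x;n_0a,n_1a,n_2a)$. By (L1), the number $L(c_\psi^a)$ does not depend on $a$.

**Lemma 3.2.** *$L(c^a_\psi)=0$.*

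*Proof.* Choose an even Lipschitz function on $T^1\Sigma$ equal to $0$ near $\hat\Lambda^+$ and to $1$ near $\hat\Lambda^-$. It splits $\psi$ into two functions of the same kind, one vanishing near $\hat\Lambda^+$ and the other near $\hat\Lambda^-$. Since we may replace $(T,h)$ by $(T^{-1},h^{-1})$, it suffices to treat the first.

Take for $a$ a fixed point of a nontrivial element of $N$. By (L4),
$$L(c_\psi^a)=L\big(c_\psi^{h^ka}\big)=L\big((T^k)^*c_\psi^{h^ka}\big).$$
The value of the last cocycle at $(\omega;n_0,n_1,n_2)$ is
$$\delta q_\psi\big(T^k\omega;\ h^k(n_0a),\,h^k(n_1a),\,h^k(n_2a)\big).$$
Fix $n_0,n_1,n_2$. For large $k$, Lemma 2.3 shows that $\psi$ vanishes along all sides of this ideal triangle, so the value is zero. These cocycles are uniformly bounded, and (L2) finishes the proof. ∎

### 3.3. Approximation

The next argument is related to the pointwise density of counting quasimorphisms [Gr]. We need approximations whose coboundaries are uniformly bounded.

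**Lemma 3.3.** *If $q$ is a $1$-cochain and $\delta q$ is bounded, then $L(\delta q)=0$.*

*Proof.* After adding a bounded cochain we may assume that $q$ is antisymmetric. Let $\{\chi_n\}_{n\in N}$ be a smooth, compactly supported, equivariant partition of unity on $\mathbf H^2$. Suppressing the variable $x$, put
$$\tilde q(p,p')=\sum_{n,n'}\chi_n(p)\chi_{n'}(p')\,q(n,n').$$
Then $\tilde q$ is antisymmetric and $\delta\tilde q$ is bounded. On an orbit $Np_0\subset\mathbf H^2$ it differs from $q$ by a bounded cochain.

The function $\tilde q$ is uniformly Lipschitz in each variable. Indeed, if $n_0p_0$ and $n_1p_0$ are a bounded distance apart, then $q(n_0,n)-q(n_1,n)$ is bounded independently of $n$, because $\delta q$ is bounded.

Let $\gamma\colon[0,\ell]\to\mathbf H^2$ be a geodesic segment and let $R\ge1$. For $t\in\mathbf R$, let $t_\pm$ be the point of $[0,\ell]$ nearest to $t\pm R/2$. Define
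$$q_R(\gamma)=\frac1R\int_{\mathbf R}\tilde q\big(\gamma(t_-),\gamma(t_+)\big)\,dt .$$
This antisymmetric cochain has three properties.

(a) *$q_R\to\tilde q$ pointwise as $R\to\infty$.* When $R>\ell$, the integrand equals $\tilde q(\gamma(0),\gamma(\ell))$ on an interval of length $R-\ell$. Elsewhere it vanishes outside a set of length $2\ell$.

(b) *For fixed $R$, $q_R$ is a bounded distance from some $q_\psi$.* Take
$$\psi(v)=R^{-1}\tilde q\big(\gamma_v(-R/2),\gamma_v(R/2)\big),$$
where $\gamma_v$ is the geodesic tangent to $v$. The two integrals differ only for $t$ within $R/2$ of an endpoint.

(c) *$\delta q_R$ is bounded independently of $R$.* Cutting a segment at a parameter $s$ changes the integrand only when $|t-s|<R/2$, and then by at most $\|\delta\tilde q\|_\infty$. So it changes $q_R$ by at most $\|\delta\tilde q\|_\infty$. Cut the sides of a triangle where they touch the inscribed circle. The two pieces issuing from a vertex have a common length $\ell$, and at parameter $t$ they are at distance at most $Ce^{t-\ell}$. By the Lipschitz bound, their values under $q_R$ differ by at most
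$$\frac{C'}{R}\int_{-R/2}^{\ell+R/2}\big(e^{t_--\ell}+e^{t_+-\ell}\big)\,dt\le C'' .$$
The two pieces occur with opposite signs in $\delta q_R$, which proves (c).

Restrict all these cochains to $Np_0$. By (b), (L1) and Lemma 3.2 we have $L(\delta q_R)=0$. By (a), (c) and (L2) we get $L(\delta q)=L(\delta\tilde q)=0$. ∎

*Proof of Proposition 3.1.* By Poincaré duality, the map $c\mapsto c(\cdot\,;z)$ identifies $H^2(N;L^\infty(X))$ with the coinvariants of $L^\infty(X)$.

Every $u\in L^\infty(X)$ is represented by a bounded cocycle $c_u$, as follows. Let $D\subset\mathbf H^2$ be a compact fundamental polygon. Consider the $2$-form equal on $nD$ to $u(n^{-1}x)/\mathrm{Area}(D)$ times the area form. Integrate it over geodesic triangles with vertices in $Np_0$.

By (L2), there is $w\in L^1(X)$ with $L(c_u)=\int wu$ for all $u$. If $u$ has the form $v\circ n-v$, then $c_u$ is a coboundary, so $L(c_u)=0$ by Lemma 3.3. Thus $w$ is $N$-invariant.

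Finally, let $c$ be a bounded cocycle and put $u=c(\cdot\,;z)$. Then $c-c_u$ is a coboundary, and Lemma 3.3 gives $L(c)=\int wu=\int w\,e(c)$. ∎

## 4. Boundary homeomorphisms

Choose an $N'$-equivariant map $f\colon\Omega\to N'$ and a point $a'\in\partial N'$. Put $f_\omega(n)=f(n^{-1}\omega)$ and
$$c'(\omega;n_0,n_1,n_2)=\mathrm{or}\big(f_\omega(n_0)a',f_\omega(n_1)a',f_\omega(n_2)a'\big).$$

**Lemma 4.1 (The Euler number is maximal).** *There is an invariant function $\varepsilon\colon X\to\{\pm1\}$ with $e(c')=\varepsilon\|\Sigma\|$.*

*Proof.* The maps $f_\omega f'_\omega\colon N'\to N'$ form an equivariant choice of vertices. So for every invariant set $A\subset\Omega$,
$$L(1_Ac')=m(N\backslash A)\,\|\Sigma'\| .$$
Taking $A=\{w=0\}$ in Proposition 3.1 shows that $w\neq0$ almost everywhere. Let $\varepsilon$ be the sign of $w$. Then (3.1), Proposition 3.1 and (L3) give
$$m(Y)\|\Sigma'\|=\int w\,e(c')\le\|\Sigma\|\int|w|=L(\varepsilon\cdot\mathrm{or})\le m(Y)\|\Sigma'\| .$$
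Equality holds throughout, and the lemma follows. ∎

**Proposition 4.2 (Circles respected).** *There is an equivariant map $\phi\colon\Omega\to\mathrm{Homeo}(\partial N,\partial N')$. It satisfies*
$$\phi_{T\omega}=\theta_\omega\,\phi_\omega\,h^{-1}. \tag{4.1}$$

*Proof.* The action of $N$ on $\partial N$ with Lebesgue measure is amenable [Zi]. Hence there is a map $\beta\colon\Omega\times\partial N\to\mathrm{Prob}(\partial N')$ with $\beta((n,n')\omega,n\xi)=n'\beta(\omega,\xi)$. Extend $\mathrm{or}$ multilinearly to measures, and put
$$C(\xi_0,\xi_1,\xi_2)=\frac1{m(X)}\int_X\varepsilon(\omega)\,\mathrm{or}\big(\beta(\omega,\xi_0),\beta(\omega,\xi_1),\beta(\omega,\xi_2)\big)\,dm(\omega).$$
This is an alternating $N$-invariant cocycle with $|C|\le1$.

Integrating $C$ against visual measures gives a continuous cocycle on triples in $\mathbf H^2$. On an orbit, this cocycle differs from the average of $\varepsilon c'$ by an equivariant change of vertices. By Lemma 4.1, its value on $[\Sigma]$ is $\|\Sigma\|$.

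Averaging over $N\backslash\mathrm{PSL}_2(\mathbf R)$ does not change the value on $[\Sigma]$. It turns $C$ into $t\cdot\mathrm{or}$, where $t$ is the mean of $C$ over positively oriented triples modulo $N$. Therefore $t=1$, and $C=\mathrm{or}$ almost everywhere.

Let $\sigma_\omega=\int\delta_\xi\otimes\beta(\omega,\xi)\,d\xi$, a probability measure on $\partial N\times\partial N'$. For almost every $\omega$ we have shown that
$$\mathrm{or}(\eta_0,\eta_1,\eta_2)=\varepsilon(\omega)\,\mathrm{or}(\xi_0,\xi_1,\xi_2)$$
for $\sigma_\omega^3$-almost every triple of points $(\xi_i,\eta_i)$. In particular, the second marginal of $\sigma_\omega$ has no atoms.

Cut both circles at the coordinates of a $\sigma_\omega$-generic point, and orient the second according to $\varepsilon(\omega)$. Almost every pair of points is then ordered in the same way by both coordinates. So $\sigma_\omega$ is carried by the set $\{F(\xi)=F'(\eta)\}$, where $F,F'$ are the continuous distribution functions of its marginals. This set is the graph of a homeomorphism provided that the support $E_\omega$ of the second marginal is all of $\partial N'$.

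The map $\omega\mapsto E_\omega$ is defined on $Y$ and is $N'$-equivariant. If $E_\omega$ omits the repelling point of some $n'\ne1$, then $n'^kE_\omega$ converges to a point. Since $E_\omega$ is not a point, Poincaré recurrence excludes this almost surely. Repelling points are dense, so $E_\omega=\partial N'$.

The support of $\sigma_\omega$ is therefore the graph of a homeomorphism $\phi_\omega$, which depends equivariantly on $\omega$. The map $\omega\mapsto\theta_\omega^{-1}\phi_{T\omega}h$ is also equivariant, so (4.1) follows from Lemma 2.2. ∎

## 5. Symmetric couplings respect the laminations

### 5.1. Invariance of the image laminations

A homeomorphism of circles carries laminations to laminations, through the endpoints of their leaves.

**Proposition 5.1 (Laminations respected).** *For almost every $\omega$, both $\phi_\omega(\Lambda^+)$ and $\phi_\omega(\Lambda^-)$ are $N'$-invariant.*

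*Proof.* It is enough to treat $\Lambda^-$, since we may invert $T$ and $h$. Replace them by suitable powers. Enumerate the complementary polygons $P_1,P_2,\dots$ of $\Lambda^-$, and let $g_i=n_ih$ be the corresponding automorphisms from §2.2. Put $T_i=n_iT$.

Regard $X$ as a fundamental domain for $N'$. For $x\in X$, let $x_{i,k}\in X$ be the point in the $N'$-orbit of $T_i^kx$. The map $x\mapsto x_{i,k}$ preserves measure. By (4.1),
$$\alpha_{i,k}\,\phi_x=\phi_{x_{i,k}}\,g_i^k\qquad\text{for some}\quad\alpha_{i,k}\in N'\,\theta_{T^{k-1}x}\cdots\theta_{Tx}\theta_x . \tag{5.1}$$
The coset on the right does not depend on $i$, because $\theta$ is $N$-invariant.

Given $\epsilon>0$, choose compact sets $C_i\subset\mathrm{Homeo}(\partial N,\partial N')$ with $m\{x:\phi_x\notin C_i\}<2^{-i}\epsilon$. For each $k$, outside a set of measure less than $\epsilon$ we have $\phi_{x_{i,k}}\in C_i$ for every $i$. By Fatou's lemma, this happens for infinitely many $k$ outside a set of measure at most $\epsilon$.

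Thus for almost every $x$ there is a subsequence along which every $\phi_{x_{i,k}}$ converges to a homeomorphism. Fix such an $x$ and such a subsequence. By (5.1), the sequence $\alpha_{i,k}$ *collapses* the polygon $\phi_x(P_i)$ in the following sense. On each open arc between consecutive vertices it converges locally uniformly to a constant, and different arcs give different constants.

Fix $i,j$ and $n'\in N'$. Put $P=\phi_x(P_i)$ and $P'=n'\phi_x(P_j)$. The sequence $\alpha_{j,k}n'^{-1}$ collapses $P'$. By (5.1) it equals $\nu_k\alpha_{i,k}$, with $\nu_k\in N'$. We claim that no side of $P'$ crosses a side of $P$.

If $\nu_k$ has a constant subsequence, then $P=P'$. Otherwise the convergence property of $N'$ gives a subsequence of $\nu_k$ converging locally uniformly to a constant away from one point. Then $\nu_k\alpha_{i,k}$ converges to this same constant on all the arcs of $P$ except possibly one. But its limit takes different values on the two sides of each vertex of $P'$. So all vertices of $P'$ lie in the closure of the exceptional arc. This proves the claim.

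Sides of polygons are dense, and crossing is an open condition. Hence the laminations $\Lambda=\phi_x(\Lambda^-)$ and $n'\Lambda$ do not cross. Every leaf of one is therefore a leaf or a diagonal of the other. There are only countably many diagonals, whereas every neighborhood of a leaf contains uncountably many leaves. Both laminations are closed, so $n'\Lambda=\Lambda$. ∎

### 5.2. Symmetries of a pair of laminations

The following lemma uses the rectangles which underlie veering triangulations [Gu].

**Lemma 5.2 (Countably many symmetries).** *The group $\mathcal A$ of homeomorphisms of $\partial N$ preserving both $\Lambda^+$ and $\Lambda^-$ is countable.*

*Proof.* Give the universal cover of $\Sigma$ the singular flat structure of $h$. This plane, with its horizontal and vertical foliations, is recovered from the crossing pattern of the two laminations [CB, §6]. So $\mathcal A$ acts on it by homeomorphisms preserving both foliations.

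Call two singular points *adjacent* if they are opposite corners of a rectangle, with horizontal and vertical sides, containing no other singular point. The group $\mathcal A$ preserves adjacency. There are no horizontal or vertical saddle connections. So the adjacency graph contains the $1$-skeleton of the Delaunay decomposition by squares [Gu, §2], and it is connected. There are countably many adjacent pairs, so it suffices to show that an element $g\in\mathcal A$ fixing two adjacent points $p,q$ is trivial.

Consider a quadrant at $p$, and the set $S$ of points adjacent to $p$ in that quadrant. By minimality of the foliations, $S$ is nonempty. It projects injectively to each of the two prongs bounding the quadrant.

Each projection is locally finite in the open prong. Indeed, a rectangle without interior singularities whose width is bounded below has bounded height, again by minimality, and the singular set is discrete. Consequently, if $g$ preserves the quadrant and fixes a point of either open prong, then it fixes $S$ pointwise. It then fixes a point of the other open prong as well.

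Our element $g$ preserves the rectangle spanned by $p$ and $q$. It thus preserves two consecutive prongs at $p$, and hence all of them. It fixes the projections of $q$ to those two prongs. Going around $p$ one quadrant at a time, we find that $g$ fixes every point adjacent to $p$.

By connectedness, $g$ fixes every singular point and preserves every prong. The endpoints of the prongs are dense in $\partial N$, so $g$ is the identity. ∎

### 5.3. Proofs of Theorems 1.4 and 1.3

*Proof of Theorem 1.4.* By Proposition 5.1, the rule $n'\mapsto\phi_\omega^{-1}n'\phi_\omega$ defines a homomorphism $N'\to\mathcal A$. This homomorphism determines $\phi_\omega$, because $N'$ has trivial centralizer in $\mathrm{Homeo}(\partial N')$. There are only countably many such homomorphisms, since $N'$ is finitely generated and $\mathcal A$ is countable. So $\phi$ takes countably many values. By Lemma 2.1, almost all of them are commensurations. ∎

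*Proof of Theorem 1.3.* Let $\kappa\colon\Omega\to\Gamma/N$ and $\kappa'\colon\Omega\to\Gamma'/N'$ be the given maps. Both are $N\times N'$-invariant. Each level set of $(\kappa,\kappa')$ of positive measure is a coupling of $N$ and $N'$.

Put $\Omega_0=\kappa'^{-1}(1)$. Choose $\gamma\in\Gamma$ acting on $N$ as a pseudo-Anosov automorphism $h$, and choose a set-theoretic section $s\colon\Gamma'/N'\to\Gamma'$. Define
$$T\omega=s(\kappa'(\gamma\omega))^{-1}\,\gamma\,\omega\qquad(\omega\in\Omega_0).$$
This is a measure preserving bijection of $\Omega_0$. It satisfies the identity defining an $h$-symmetry, with $\theta_\omega$ given by conjugation by $s(\kappa'(\gamma\omega))^{-1}$.

On the $N\times N'$-invariant subsets of $\Omega_0$, consider the two measures $m(N'\backslash A)$ and $m(N\backslash A)$. The first is finite, and the second is $\sigma$-finite because of $\kappa$. They are equivalent and $T$-invariant, so their Radon–Nikodym derivative is $T$-invariant. Its sublevel sets exhaust $\Omega_0$ by $T$-invariant couplings of $N$ and $N'$.

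Theorem 1.4 now gives an $N\times N'$-equivariant map $\Omega_0\to\mathcal C(N,N')$. Translating by the elements in the image of $s$ extends it to an $N\times N'$-equivariant map $\phi$ on all of $\Omega$.

By Lemma 2.2, applied to the level sets of $(\kappa,\kappa')$, such a map is unique. For $(g,g')\in\Gamma\times\Gamma'$, the map $\omega\mapsto g'^{-1}\phi_{(g,g')\omega}\,g$ is another one, since $N$ and $N'$ are normal. So $\phi$ is $\Gamma\times\Gamma'$-equivariant. The last assertion follows from Lemma 2.1. ∎

## 6. Finding the fibers

Here we use the method of Monod and Shalom [MS]. Let $\Omega$ be a coupling of $\Gamma$ and $\Gamma'$, and let $A\lhd\Gamma$ and $B\lhd\Gamma'$. Write $A\prec B$ if there is an $A$-invariant, $\Gamma'$-equivariant map $\Omega\to\Gamma'/B$. Define $B\prec A$ symmetrically. Write $A\sim B$ if both hold. Thus $\Omega$ preserves fibers exactly when $N\sim N'$.

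Call a group $G$ *admissible* if it is torsion-free and $H^2_b(G;\ell^2G)\neq0$. By [Ha], the nonvanishing holds for every group with a nonelementary acylindrical action on a hyperbolic space. So the base $Q$ of a bundle group is admissible.

Every torsion-free group between $N$ and $\mathrm{Aut}^+(N)$ is also admissible. Indeed, $\mathrm{Aut}^+(N)$ is the mapping class group of the once-punctured surface. It acts acylindrically on the curve graph of that surface [Bo], and $N$ contains independent pseudo-Anosov classes [Kr].

**Lemma 6.1.** *Let $\Gamma$ be a surface group extension, and suppose that $\Gamma'/B$ is admissible. On some invariant subset of $\Omega$ of positive measure, $N\prec B$ or $K\prec B$.*

*Proof.* Put $G=\Gamma'/B$ and $V=L^2(B\backslash\Omega)$. In degree two, inflation is injective [Mon, §12], and so is induction through a coupling [MS, Theorem 4.4]. This gives injections
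$$H^2_b(G;\ell^2G)\to H^2_b(\Gamma';\ell^2G)\to H^2_b(\Gamma;V).$$
Since $N$ is finitely generated with centralizer $K$, there is an exact sequence [BM, Theorem 13]
$$H^2_b(\Gamma/N;V^N)\to H^2_b(\Gamma;V)\to H^2_b(N;V^K).$$
Hence $V$ has a nonzero $A$-invariant vector $v$, where $A$ is $N$ or $K$.

For almost every $\omega$, the function $g\mapsto|v(g^{-1}\omega)|$ lies in $\ell^2G$. It is nonzero on an $A\times\Gamma'$-invariant set $\Omega_1$ of positive measure, and there it attains its maximum on a finite nonempty subset of $G$. As $G$ is torsion-free, it acts freely on such subsets, so they can be mapped equivariantly to $G$. This gives the required map on $\Omega_1$.

Since $A$ is normal, the same is true on each translate $\gamma\Omega_1$. Patching these maps gives $A\prec B$ on $\Gamma\Omega_1$. ∎

**Proposition 6.2 (Commuting normal subgroups respected).** *Let $\Gamma,\Gamma'$ be surface group extensions such that $Q,\bar\Gamma,Q',\bar\Gamma'$ are admissible and $K$ is infinite. If they have a coupling $\Omega$, then $K'$ is infinite. Moreover, $\Omega$ is the disjoint union of two invariant sets, possibly null, such that:*

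1. *on the first, $N\sim N'$ and $K\sim K'$;*
2. *on the second, $N\sim K'$ and $K\sim N'$.*

*Proof.* By exhaustion, it suffices to find an invariant set of positive measure on which one of the alternatives holds. We make two observations about an infinite normal subgroup $A$ of $\Gamma$.

(i) *We cannot have both $A\prec N'$ and $A\prec K'$.* The group $\Gamma'$ acts freely on $\Gamma'/N'\times\Gamma'/K'$. So the two relations would give an $A$-invariant fundamental domain for $\Gamma'$. This is impossible: that domain has finite measure, and the infinite group $A$ has a fundamental domain in $\Omega$. For the same reason, $A\prec1$ is impossible.

(ii) *If $A_1\lhd\Gamma$ and $A\cap A_1=1$, we cannot have $A\prec B$ and $B\prec A_1$.* Let $\Omega_0$ be a level set of the map giving $A\prec B$. Then $A$ acts on the finite measure space $B\backslash\Omega_0$. The second relation maps this space equivariantly to the countable free $A$-set $\Gamma/A_1$, which is impossible.

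Apply Lemma 6.1 with $B=N'$, and then on the resulting subset with $B=K'$. By (i), either $N\prec N'$ and $K\prec K'$, or $N\prec K'$ and $K\prec N'$. In both cases $K'\ne1$. So $K'$ is infinite, since it embeds in the torsion-free group $Q'$.

We may now exchange $\Gamma$ and $\Gamma'$, and obtain the same dichotomy in the other direction on a smaller invariant set. By (ii), the two alternatives match. ∎

## 7. Changing the base

We now construct the equivalences in Theorem 1.1. Let $G$ be a countable group with a surjection to $H$. For a homomorphism $\rho\colon Q\to H$, write $G\times_HQ$ for the fiber product.

**Lemma 7.1 (Free bases).** *Let $F,F'$ be finitely generated nonabelian free groups, with non-injective homomorphisms onto finite index subgroups of $H$. Then $G\times_HF$ and $G\times_HF'$ have isomorphic finite index subgroups.*

*Proof.* By M. Hall's theorem, a nontrivial element of the kernel belongs to a basis of some finite index subgroup. It remains a basis element in any further finite index subgroup containing it. So we may assume that $F$ and $F'$ have the same image $H_1$, and that each has a basis element in the kernel.

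Let $r,r'$ be their ranks. The images of the two bases are generating tuples $(1,x_1,\dots,x_{r-1})$ and $(1,x_1',\dots,x'_{r'-1})$ of $H_1$.

Map $F$ to $\mathbf Z/k$, sending the first basis element to a generator and the others to zero. The kernel has rank $k(r-1)+1$. It has a basis whose image in $H_1$ consists of $1$ and $k$ copies of each $x_i$. Do the same for $F'$ and $k'$, choosing $k(r-1)=k'(r'-1)$ large.

Nielsen moves first replace the repeated entries by $1$. Further moves bring both tuples to
$$(x_1,\dots,x_{r-1},x_1',\dots,x_{r'-1}',1,\dots,1).$$
So the two kernels are isomorphic by an isomorphism commuting with the maps to $H$. Their fiber products with $G$ are then isomorphic. ∎

The next proof uses planar duality as in Gaboriau [Ga2]. We must also keep track of the homomorphism to $H$.

**Lemma 7.2 (Surface bases).** *Let $Q$ be the fundamental group of a closed oriented surface of genus at least $2$, and let $\rho\colon Q\to H$ be surjective and not injective. Then $G\times_HQ$ is measure equivalent to $G\times_HF$, for some $F$ as in Lemma 7.1.*

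*Proof.* The kernel of $\rho$ contains a nonabelian free group of finite rank. A finite index subgroup of that free group corresponds to a cover whose compact core has genus at least $2$. By Scott's theorem [Sc], this core embeds in a finite cover of the closed surface. After passing to a finite index subgroup of $Q$, we therefore have standard generators $a_1,b_1,\dots,a_g,b_g$ with $a_1,b_1,a_2\in\ker\rho$.

The Cayley complex of $Q$ is a tiling of the plane. Join two tiles when they share an edge labelled $a_1$ or $b_1$. Two of the side pairings of a tile generate a free group of rank two, so this graph is a disjoint union of $4$-regular trees.

Give its edges independent uniform labels, and let $Z$ be the resulting Bernoulli space. The wired minimal spanning forest is an equivariant function of the labels, and almost surely all its components are infinite and one-ended [LPS]. Delete from the Cayley graph the edges dual to this forest.

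What remains is a spanning tree. A cycle would enclose a finite component of the forest, so there are no cycles. Each deleted edge cuts off a finite subtree of the forest, and the boundary of the corresponding union of tiles joins the ends of that edge. So the remaining graph is connected.

Exactly one edge has been deleted per tile. Thus the orbit relation of $Q$ on $Z$ has a treeing consisting of $a_2,b_2,\dots,a_g,b_g$ and restrictions of $a_1,b_1$ to sets of total measure $1$.

The transformation $a_2$ is ergodic. We can therefore slide the ends of the remaining $a_1$- and $b_1$-edges along $a_2$-orbits until their initial points, and likewise their terminal points, cover $Z$ exactly once. They then define a single transformation $t$. The new graph is still a treeing, since sliding does not change the graph obtained by contracting the $a_2$-orbits.

Hence the free group $F=\langle t,a_2,b_2,\dots,a_g,b_g\rangle$ acts freely on $Z$, with the same orbits as $Q$. Define $\rho_F\colon F\to H$ by $\rho_F(t)=1$ and by $\rho$ on the other generators. Since $t$ moves points within orbits of $\ker\rho$, the equation $qz=fz$ implies $\rho(q)=\rho_F(f)$.

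Finally, choose a free probability measure preserving action of $G$ on a space $W$. Both $G\times_HQ$ and $G\times_HF$ act freely on $W\times Z$, and they have the same orbits. So they are measure equivalent. ∎

## 8. Proofs of Theorems 1.1 and 1.2

To pass from self-couplings to arbitrary groups we use Furman's representation theorem [Fu], in the following form [Ki2, Theorem 3.5].

**Theorem 8.1.** *Let $\pi\colon\Gamma\to\mathcal G$ be a homomorphism of countable groups such that every nontrivial element of $\mathcal G$ has infinitely many conjugates under $\pi(\Gamma)$. Suppose that every self-coupling of $\Gamma$ has an equivariant map to $\mathcal G$. Then for every coupling $\Omega$ of $\Gamma$ with a countable group $\Delta$, there are a homomorphism $\rho\colon\Delta\to\mathcal G$ and an equivariant map $\Omega\to\mathcal G$. If $\pi$ is injective, then $\rho$ can be chosen to have finite kernel.*

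By Lemma 2.1, the image $\rho(\Delta)$ is commensurable with a conjugate of $\pi(\Gamma)$.

*Proof of Theorem 1.1.* All the assertions are insensitive to finite index subgroups, and $\mathrm{Mod}(\Sigma)$ is virtually torsion-free. So we may assume that both monodromy groups are torsion-free. Then $Q,\bar\Gamma,Q',\bar\Gamma'$ are admissible. The group $K$ is a nontrivial normal subgroup of infinite index in $Q$, so it is free of infinite rank.

**(1) implies (2).** Let $\Omega$ be a coupling. By Proposition 6.2, $K'$ is infinite. If $K\sim N'$ on an invariant set of positive measure, then a common level set of the two maps is a coupling of $K$ and $N'$. This contradicts the proportionality of $\ell^2$-Betti numbers [Ga1], since the first $\ell^2$-Betti number is infinite for $K$ and finite for $N'$. So $\Omega$ preserves fibers, and Theorem 1.3 shows that the monodromies are commensurable.

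**(2) implies (1).** Identify the two circles by a commensuration as in the definition. The group $N_0=N\cap N'$ is normal in $\bar\Gamma\cap\bar\Gamma'$, and the quotient embeds in $\mathrm{Out}(N_0)$. Choose a finite index subgroup $G<\bar\Gamma\cap\bar\Gamma'$ containing $N_0$ such that $H=G/N_0$ is torsion-free. Then $G\cap N=N_0=G\cap N'$.

The preimage of $G$ in $\Gamma$ is therefore $G\times_HQ_1$, where $Q_1$ has finite index in $Q$ and $Q_1\to H$ is onto with kernel $K$. The same holds for $\Gamma'$. Lemmas 7.1 and 7.2 show that $\Gamma$ and $\Gamma'$ are measure equivalent. When both bases are free, Lemma 7.1 gives isomorphic finite index subgroups, and this condition in turn implies (1).

**Other groups.** We have seen that every self-coupling of $\Gamma$ preserves fibers. By Theorem 1.3 it maps equivariantly to the countable group $\mathcal G=\mathcal C(N,N)$. A nontrivial element of $\mathcal G$ commutes with no finite index subgroup of $N$, so it has infinitely many $N$-conjugates. Theorem 8.1, applied to $\Gamma\to\bar\Gamma<\mathcal G$, gives the last assertion. ∎

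*Proof of Theorem 1.2.* After passing to a finite index subgroup, we may assume that $\Gamma/N_1N_2$ is torsion-free and that both monodromies preserve orientation.

Since the monodromies are injective, each of $N_1,N_2$ is the centralizer of the other. Hence $\Gamma/N_2$ lies between $N_1$ and $\mathrm{Aut}^+(N_1)$, and $\Gamma/N_1$ lies between $N_2$ and $\mathrm{Aut}^+(N_2)$. Both quotients are admissible.

Let $\mathcal G$ be the group of homeomorphisms of $\partial N_1\sqcup\partial N_2$ which restrict to a commensuration on each circle; they may exchange the circles. This group is countable, and $\Gamma$ embeds in it. No nontrivial element of $\mathcal G$ commutes with a finite index subgroup of $N_1\times N_2$.

Apply Proposition 6.2 to a self-coupling of $\Gamma$, with $N=N'=N_1$ and $K=K'=N_2$. On one invariant set we have $N_1\sim N_1$ and $N_2\sim N_2$. On its complement we have $N_1\sim N_2$ and $N_2\sim N_1$.

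The group $\Gamma$ is an irreducible surface group extension with respect to either fiber. So on each of the two sets, Theorem 1.3 applies to both matched pairs of fibers. The resulting commensurations together give an equivariant map from the self-coupling to $\mathcal G$.

By Theorem 8.1, any countable group measure equivalent to $\Gamma$ maps with finite kernel onto a subgroup of $\mathcal G$ commensurable with a conjugate of $\Gamma$. It is therefore virtually isomorphic to $\Gamma$. ∎

## 9. Closing remarks

### 9.1. The hypotheses

Some hypothesis on the monodromy is needed in Theorem 1.3. The groups $N\times Q$ and $F_2\times Q$ are measure equivalent, and the fiber preserving self-couplings of $N\times Q$ include those built from arbitrary self-couplings of $N$.

Preservation of fibers is also needed. If $\Gamma$ and $\Gamma'$ are the groups of two pseudo-Anosov mapping tori, then $\mathrm{PSL}_2(\mathbf C)$ is a coupling between them whether or not their monodromies are commensurable.

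### 9.2. Injective monodromy

Theorem 1.3 applies to irreducible bundle groups with injective monodromy. The argument of §6 does not, because it needs an infinite centralizer $K$. We make no claim here about arbitrary couplings of those groups. For such a group, Theorems 1.3 and 8.1 reduce superrigidity to showing that its self-couplings preserve fibers.

## References

[BFS] U. Bader, A. Furman and R. Sauer, *Integrable measure equivalence and rigidity of hyperbolic lattices*, Invent. Math. 194 (2013).

[BG] J. Barge and É. Ghys, *Surfaces et cohomologie bornée*, Invent. Math. 92 (1988).

[Bo] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).

[BM] M. Burger and N. Monod, *Continuous bounded cohomology and applications to rigidity theory*, Geom. Funct. Anal. 12 (2002).

[CSW] D. Calegari, H. Sun and S. Wang, *On fibered commensurability*, Pacific J. Math. 250 (2011).

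[CB] A. Casson and S. Bleiler, *Automorphisms of surfaces after Nielsen and Thurston*, Cambridge Univ. Press, 1988.

[CK] I. Chifan and Y. Kida, *OE and W\* superrigidity results for actions by surface braid groups*, Proc. London Math. Soc. 111 (2015).

[FM] B. Farb and L. Mosher, *The geometry of surface-by-free groups*, Geom. Funct. Anal. 12 (2002).

[Fu] A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices*, Ann. of Math. 150 (1999).

[Ga1] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).

[Ga2] D. Gaboriau, *Examples of groups that are measure equivalent to the free group*, Ergodic Theory Dynam. Systems 25 (2005).

[Gr] R. Grigorchuk, *Some results on bounded cohomology*, in Combinatorial and geometric group theory, Cambridge Univ. Press, 1995.

[Gu] F. Guéritaud, *Veering triangulations and Cannon–Thurston maps*, J. Topol. 9 (2016).

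[Ha] U. Hamenstädt, *Bounded cohomology and isometry groups of hyperbolic spaces*, J. Eur. Math. Soc. 10 (2008).

[Io] A. Iozzi, *Bounded cohomology, boundary maps, and rigidity of representations into $\mathrm{Homeo}_+(S^1)$ and $\mathrm{SU}(1,n)$*, in Rigidity in dynamics and geometry, Springer, 2002.

[Ki1] Y. Kida, *Measure equivalence rigidity of the mapping class group*, Ann. of Math. 171 (2010).

[Ki2] Y. Kida, *Rigidity of amalgamated free products in measure equivalence*, J. Topol. 4 (2011).

[Kr] I. Kra, *On the Nielsen–Thurston–Bers type of some self-maps of Riemann surfaces*, Acta Math. 146 (1981).

[LPS] R. Lyons, Y. Peres and O. Schramm, *Minimal spanning forests*, Ann. Probab. 34 (2006).

[Ma] A. Margolis, *The geometry of groups containing almost normal subgroups*, Geom. Topol. 25 (2021).

[Mon] N. Monod, *Continuous bounded cohomology of locally compact groups*, Lecture Notes in Math. 1758, Springer, 2001.

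[MS] N. Monod and Y. Shalom, *Orbit equivalence rigidity and bounded cohomology*, Ann. of Math. 164 (2006).

[Mos] L. Mosher, *Fiber respecting quasi-isometries of surface group extensions*, preprint, 2003.

[Sc] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978); correction, 32 (1985).

[Zi] R. Zimmer, *Ergodic theory and semisimple groups*, Birkhäuser, 1984.
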